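\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\lr}[1]{{\langle #1\rangle}}
\newcommand{\sd}{\operatorname{s}^{\mathrm{diff}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
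\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}

\title[Transformation rules and positive differential signature]{Transformation rules and singularities of positive differential signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the transformation rule of Jeffries and Smirnov to arbitrary finite extensions of local domains. We then prove that a normal singularity in characteristic zero with positive differential signature is of klt type. It follows that the reciprocal of the differential signature bounds the order of the topological local fundamental group, with equality exactly for quotient singularities. In positive characteristic we obtain the bound on the \'etale fundamental group without assuming F-purity.
\end{abstract}

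\maketitle

\section{Introduction}

Carvajal-Rojas, Schwede, and Tucker \cite{CRST} bounded the local \'etale fundamental group of a strongly F-regular singularity by the reciprocal of its F-signature. Their main tool was a rule for how F-signature changes under quasi-\'etale covers. Jeffries and Smirnov \cite[Theorem~2.10]{JS} proved such a rule for a class of multiplicities defined by families of ideals, for split quasi-\'etale extensions of excellent normal Henselian domains. The class contains the differential signature $\sd(R)$ of Brenner, Jeffries, and N\'u\~nez-Betancourt \cite{BJN}. They deduced that the local \'etale fundamental group of a normal singularity has order at most $1/\sd(R)$, assuming F-purity in positive characteristic \cite[Theorem~4.6]{JS}.

Our first result computes the defect in the rule for any finite extension and any bounded family of ideals.

\begin{theoremx}[Theorem~\ref{rule}]\label{A}
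Let $(R,\m,k)\subseteq(S,\n,l)$ be a module-finite extension of Noetherian local domains of dimension $d>0$. Let $J_\bullet$ be a bounded family of ideals of $S$, and set $I_n=J_n\cap R$. Then
\[
[S:R]\,\ell_R(R/I_n)=[l:k]\,\ell_S(S/J_n)+\ell_R(J_n/I_nS)+O(n^{d-1}).
\]
The middle term is $O(n^{d-1})$ if the ideals $J_n$ are stable under $\End_R(S)$, or under the Galois group of a Galois extension.
\end{theoremx}

This contains the rule of \cite{JS}. It also contains the rule of Carvajal-Rojas \cite{CR} for possibly inseparable covers; whether that rule is accessible through families of ideals was left open in \cite{JS}.

The bound $1/\sd(R)$ has content only when $\sd(R)>0$, so one wants to know what this condition means geometrically. In characteristic zero it is known to imply log terminality if $R$ has dense F-pure type and a finitely generated anticanonical algebra \cite{BJN}. It also implies that $R$ is $D$-simple, that is, simple as a module over its ring of differential operators. Mallory \cite{Mal} showed that $D$-simplicity implies klt for normal $\QQ$-Gorenstein standard graded isolated singularities. Kim \cite{Kim} showed that it implies klt type for the geometric generic fiber of a family with a dense set of fibers of klt type. Our main result needs no auxiliary hypothesis. Recall that $X$ is \emph{of klt type} at a point if $(X,\Delta)$ is klt there for some effective $\QQ$-divisor $\Delta$.

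\begin{theoremx}[Theorem~\ref{klt}]\label{B}
A normal variety over an algebraically closed field of characteristic zero is of klt type at every closed point where its differential signature is positive.
\end{theoremx}

The converse fails for the cone over a smooth cubic surface \cite{Mal}. Theorem~\ref{B} lets us pass from the \'etale to the topological fundamental group and determine when the bound is attained. Write $\pi_1^{\mathrm{reg}}(X,o)$ for the fundamental group of the smooth locus of a small Euclidean neighborhood of $o$.

\begin{theoremx}[Theorems~\ref{one} and~\ref{pi}]\label{C}
Let $R$ be the Henselian local ring of a normal variety $X$ of dimension at least two, over an algebraically closed field $K$, at a closed point $o$. Suppose that $\sd(R)>0$.
\begin{enumerate}
\item In any characteristic, $|\pi_1^{\text{\'et}}(U)|\leq 1/\sd(R)$ for every open $U\subseteq\Spec R$ whose complement has codimension at least two.
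\item If $K=\CC$, then $|\pi_1^{\mathrm{reg}}(X,o)|\leq 1/\sd(R)$, with equality if and only if $o\in X$ is a quotient singularity. In particular, $\sd(R)=1$ if and only if $R$ is regular.
\end{enumerate}
\end{theoremx}

For singularities of klt type, Braun \cite{Bra} proved that $\pi_1^{\mathrm{reg}}$ is finite, and we use his theorem. Xu and Zhuang \cite{XZ} bounded its order by $d^d/\widehat{\vol}$, where $\widehat{\vol}$ is the normalized volume. Example~\ref{toric} shows that $1/\sd(R)$ can be smaller than both their bound and the F-signature bound, which answers a question in \cite[Remark~4.9]{JS}. We also deduce that every normal graded $D$-simple ring of characteristic zero is of klt type (Corollary~\ref{graded}).

The proof of Theorem~\ref{B} is by reduction modulo $p$. A height estimate shows that the operators of order $n$ keep most of their strength modulo some prime $p$ comparable to $n$. This produces a large simple module over $\End_{R^p}(R)$, and hence a direct summand of $F_*R$ of rank less than $p$. Taking traces on that summand gives a Frobenius splitting with a margin independent of $p$. The final passage from such splittings to klt type is a form of a recent theorem of Ajit and Apsley \cite{AA}; we include a proof of the version we need.

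\section{Natural multiplicities}

We use the terminology of \cite[\S2]{JS}.

\begin{definition}
A family of ideals $J_\bullet$ in a local ring $(S,\n)$ is \emph{bounded} if $\n^{an}\subseteq J_n$ for some $a$ and all $n$. An \emph{assignment} $A$ attaches a family $A(R)_\bullet$ to each ring in a category of local rings. Its multiplicities $\mathrm e_A^{+}(R)$ and $\mathrm e_A^{-}(R)$ are the upper and lower limits of $\ell(R/A(R)_n)/n^{\dim R}$. It is \emph{characteristic} if each $A(R)_n$ is stable under the automorphisms of $R$ in the category. It has the \emph{intersection property} for $R\subseteq S$ if $A(R)_n=A(S)_n\cap R$ for all $n$.
\end{definition}

\begin{theorem}[Transformation rule]\label{rule}
Let $(R,\m,k)\subseteq(S,\n,l)$ be a module-finite extension of Noetherian local domains of dimension $d>0$. Let $J_\bullet$ be a bounded family in $S$, and set $I_n=J_n\cap R$. Then
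\[
[S:R]\,\ell_R(R/I_n)=[l:k]\,\ell_S(S/J_n)+\ell_R(J_n/I_nS)+O(n^{d-1}).
\]
Moreover, $\ell_R(J_n/I_nS)=O(n^{d-1})$ in each of the following cases.
\begin{enumerate}
\item There is a nonzero $c\in R$ with $c\,\psi(J_n)\subseteq J_n$ for all $n$ and all $\psi\in\End_R(S)$.
\item The extension of fraction fields is Galois, and its Galois group preserves $S$ and every $J_n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{natural}
Let $A$ be a bounded characteristic assignment. Let $(R,\m,k)\subseteq(S,\n,l)\subseteq T$ be module-finite extensions of Noetherian local domains of positive dimension in its category. Suppose that the fraction field of $T$ is Galois over that of $R$, and that the Galois group acts on $T$ by automorphisms in the category. If $A$ has the intersection property for $R\subseteq S$ and $S\subseteq T$, then
\[[S:R]\,\mathrm e^{\pm}_A(R)=[l:k]\,\mathrm e_A^{\pm}(S).\]
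\end{corollary}

In \cite{JS}, $T$ is the normalization of $S$ in a Galois closure. Corollary~\ref{natural} shows that once $T$ and the intersection property are available, the rings need not be normal, excellent, or Henselian, and the extension need not be split or quasi-\'etale.

From now on $K$ is an algebraically closed field. Let $(R,\m)$ be the local ring of a $d$-dimensional variety over $K$ at a closed point, or its Henselization. Write $D^n_R$ for the $K$-linear differential operators of order at most $n$, and $D_R=\bigcup_n D^n_R$.

\begin{definition}[\cite{BJN}]
The differential powers and the differential signature of $R$ are
\[
\m^{\lr n}=\{f\in R\mid D_R^{n-1}f\subseteq\m\},\qquad
\sd(R)=\limsup_{n\to\infty}\frac{d!\,\ell(R/\m^{\lr n})}{n^d}.
\]
\end{definition}

We have $\m^n\subseteq\m^{\lr n}$, and $\sd$ is unchanged by Henselization \cite[Lemma~4.5]{JS}. We record two facts from \cite{BJN}.

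\begin{lemma}\label{basic}
\begin{enumerate}
\item If $f_1,\dots,f_a$ are linearly independent modulo $\m^{\lr{n+1}}$, then the map $D^n_R\to R^a$, $\delta\mapsto(\delta f_i)_i$, is surjective. Hence $a\leq\binom{n+d}{d}$ and $\sd(R)\leq1$.
\item If $\sd(R)>0$, then $R$ is $D$-simple.
\end{enumerate}
\end{lemma}
\begin{proof}
The map in (1) is surjective modulo $\m$ by definition, so Nakayama's lemma applies; the rank of $D^n_R$ is $\binom{n+d}{d}$. For (2), a proper $D_R$-stable ideal lies in every $\m^{\lr n}$. If it is nonzero, then $\ell(R/\m^{\lr n})=O(n^{d-1})$.
\end{proof}

By a \emph{normal singularity} we mean the Henselian local ring of a normal variety of dimension at least two over $K$ at a closed point. A normal domain that is module-finite over a normal singularity is again one; see the proof of \cite[Theorem~4.6]{JS}.

\begin{theorem}\label{diffrule}
Let $R\subseteq S$ be a module-finite quasi-\'etale extension of normal singularities. If it splits, then $[S:R]\sd(R)=\sd(S)$. If it does not split, then $\sd(R)=0$.
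\end{theorem}

The split case is \cite[Theorem~4.3]{JS}. The second assertion is what removes F-purity from Theorem~\ref{C}.

\section{Proof of the transformation rule}

\begin{proof}[Proof of Theorem~\ref{rule}]
Since $\m^{an}\subseteq I_n$, every finitely generated torsion $R$-module $M$ satisfies $\ell(M/I_nM)=O(n^{d-1})$. Choose a free submodule $F=\bigoplus Ry_i\subseteq S$ of rank $[S:R]$ and a nonzero $b\in R$ with $bS\subseteq F$. The inclusion $F\to S$ and the map $b\colon S\to F$ have torsion cokernels. Tensoring both with $R/I_n$ gives
\[\ell_R(S/I_nS)=[S:R]\,\ell_R(R/I_n)+O(n^{d-1}),\]
which is the formula.

Assume (1). Write $bs=\sum\psi_i(s)y_i$ with $\psi_i\in\Hom_R(S,R)\subseteq\End_R(S)$. Then $c\,\psi_i(J_n)\subseteq J_n\cap R=I_n$, so $bc\,J_n\subseteq I_nS$. Thus $J_n/I_nS$ lies in the kernel of $bc$ on $S/I_nS$. This kernel has the same length as the cokernel, which is $O(n^{d-1})$.

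Assume (2), and let $G$ be the Galois group. The elements of $G$ span, over $\operatorname{Frac}(S)$, all $\operatorname{Frac}(R)$-linear endomorphisms of $\operatorname{Frac}(S)$. Since $\End_R(S)$ is finitely generated, some nonzero $c\in R$ multiplies it into $\sum_{g\in G}Sg$. So (1) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{natural}]
Apply Theorem~\ref{rule}(2) to the family $A(T)_\bullet$, over $R$ and over $S$. Up to $O(n^{d-1})$, both $[T:R]\,\ell_R(R/A(R)_n)$ and $[l:k][T:S]\,\ell_S(S/A(S)_n)$ equal $\ell_R(T/A(T)_n)$. Divide by $[T:S]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diffrule}]
The trace generates $\Hom_R(S,R)$ as an $S$-module, and $\Tr(\n)\subseteq\m$ \cite[Lemma~3.3]{JS}. In particular, the extension splits if and only if $\Tr$ is surjective.

Let $D^n_R(S,R)$ be the module of differential operators of order at most $n$ from the $R$-module $S$ to $R$. We claim that
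\begin{equation}\label{dual}
D^n_S\longrightarrow D^n_R(S,R),\qquad\delta\longmapsto\Tr\circ\,\delta,
\end{equation}
is bijective. In terms of principal parts, the two sides are $\Hom_S(P^n_S,S)\cong\Hom_R(P^n_S,R)$ and $\Hom_R(P^n_R\otimes_RS,R)$. Both are reflexive over $R$. The map $P^n_R\otimes_RS\to P^n_S$ is an isomorphism over the \'etale locus, hence in codimension one. This proves the claim.

For $\delta\in D_R$, the claim gives $\delta\circ\Tr=\Tr\circ\,\delta'$ with $\delta'\in D_S$. So $\Tr(S)$ is a nonzero $D_R$-stable ideal. If it is proper, then $\sd(R)=0$ by Lemma~\ref{basic}.

If $\Tr$ is surjective, then $s\in\n$ if and only if $\Tr(sS)\subseteq\m$. So \eqref{dual} gives
\[\n^{\lr{n+1}}=\{s\in S\mid \delta(s)\in\m\text{ for all }\delta\in D^n_R(S,R)\}.\]
This ideal is stable under $\End_R(S)$. It contracts to $\m^{\lr{n+1}}$, because a splitting makes the restriction $D^n_R(S,R)\to D^n_R$ surjective. Now apply Theorem~\ref{rule}(1).
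\end{proof}

\begin{remark}
Let $R\subseteq S$ be a module-finite extension of F-finite local domains. Suppose that $\Hom_R(S,R)$ is freely generated over $S$ by a surjection that sends $\n$ into $\m$. The same argument identifies the $e$th splitting ideal of $S$ with the set of elements sent into $\m$ by all of $\Hom_R(F^e_*S,R)$. So Theorem~\ref{rule}(1) gives the F-signature rule of \cite{CR}, with no separability assumption.
\end{remark}

\section{Positive differential signature implies klt type}\label{sec-klt}

\begin{theorem}\label{klt}
Suppose that $K$ has characteristic zero. Let $R$ be the local ring of a normal variety $X$ at a closed point $o$. If $\sd(R)>0$, then $X$ is of klt type at $o$.
\end{theorem}

We fix notation for the whole section. We may assume that $d=\dim X>0$ and that $X=\Spec B$, where $B=K[z_1,\dots,z_N]/I$ and $o$ has ideal $\m=(z_1,\dots,z_N)$. Let $L$ be the fraction field of $B$, and let $B_{\leq m}$ be the image of the polynomials of degree at most $m$. After a linear change of variables, $B$ is finite over $K[x]=K[x_1,\dots,x_d]$, where $x_i=z_i$. Set $\partial_i=\partial/\partial x_i$.

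Choose a nonzero $c_0\in\m$ in the Jacobian ideal of $B$ such that $c_0\partial_i(B)\subseteq B$ for all $i$, and put $c=c_0^2$. Then $\partial_i(c)\in B$. So for every integer $k$,
\begin{equation}\label{twist}
c^{k+1}\circ\partial_i\circ c^{-k}=c\,\partial_i-k\,\partial_i(c)\in D^1_B.
\end{equation}

\subsection{Operators of bounded degree}
For $C>0$, let $D^{n,C}$ be the space of $\delta\in D^n_B$ such that $\delta(B_{\leq m})\subseteq B_{\leq m+Cn}$ for all $m$. The next lemma is a Fujita-type approximation, proved by the semigroup method of \cite{KK,LM}.

\begin{lemma}\label{degree}
For every $\eta>0$ there is an integer $C$ such that, for all large $n$, the subspace
\[D^{n,C}+\{\delta\in D^n_B\mid\delta(B)\subseteq\m^n\}\]
has codimension at most $\eta n^{2d}$ in $D^n_B$.
\end{lemma}
\begin{proof}
Choose a point over $o$ on a resolution of $X$, with local coordinates $t_1,\dots,t_d$. Thus $B\subseteq K[[t]]$. Let $v$ be the order of vanishing at that point. By Izumi's theorem \cite{Rees}, there is $\lambda$ such that $f\in B$ and $v(f)\geq\lambda n$ imply $f\in\m^n$. Each $\partial_i$ is an $L$-linear combination of the $\partial/\partial t_k$. So there is an integer $M>0$ with $v(\partial_if)>v(f)-M$ for all $i$ and all nonzero $f\in L$.

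Write $\delta\in D^n_B$ as $\sum_{|\alpha|\leq n}b_\alpha\partial^\alpha$. Evaluating on monomials in $x$ shows that $b_\alpha\in B$. So we may expand $\delta=\sum b_{\alpha\beta}t^\beta\partial^\alpha$ with $b_{\alpha\beta}\in K$. Order the pairs $(\alpha,\beta)\in\mathbb N^{2d}$ first by the \emph{weight} $|\beta|-M|\alpha|$, and then lexicographically. For $\delta\neq0$, let $\nu(\delta)$ be the least pair that occurs.

By the Leibniz rule and the choice of $M$, the operator $\partial^\alpha\circ b$ differs from $b\,\partial^\alpha$ by terms of weight greater than $v(b)-M|\alpha|$. Hence $\nu(\delta\delta')=\nu(\delta)+\nu(\delta')$.

Let $\Gamma_n$ be the set of those $\nu(\delta)$, for $0\neq\delta\in D^n_B$, that have weight at most $\lambda n$. Let $Z_n\subseteq D^n_B$ consist of the operators all of whose terms have weight greater than $\lambda n$. These operators send $B$ into $\m^n$. Choosing one operator for each element of $\Gamma_n$ gives a basis of $D^n_B/Z_n$.

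The sets $\{n\}\times\Gamma_n$ form a semigroup $\Gamma$ that contains $(1,0)$, and $\Gamma_n\subseteq[0,(\lambda+M)n]^{2d}$. For such a semigroup, $\#\Gamma_n/n^{2d}$ converges to the volume of its Newton--Okounkov body, normalized by the group that it generates \cite[\S1]{KK}. The bodies of the finitely generated subsemigroups exhaust the interior of the body of $\Gamma$. So some finitely generated subsemigroup $\Gamma'$ satisfies $\#(\Gamma_n\setminus\Gamma'_n)\leq\eta n^{2d}$ for all large $n$.

Choose operators that realize the generators of $\Gamma'$. Each lifts to a differential operator on $K[z]$, so each raises degrees by at most some constant $C$. Every element of $\Gamma'_n$ is realized by a product of at most $n$ of them that has order at most $n$. Such a product lies in $D^{n,C}$.
\end{proof}

\subsection{Reduction modulo $p$}
Fix a monic Gr\"obner basis $g_1,\dots,g_s$ of $I$ for a degree-compatible order, and a polynomial representing $c$. Choose a finitely generated subring $\Lambda\subseteq K$ over which the data above are defined. We arrange that the model $B_\Lambda$ is finite over $\Lambda[x]$, say with $r$ generators. The standard monomials form a $\Lambda$-basis of $B_\Lambda$.

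After localizing, $\Lambda$ is finite and free over a ring $\ZZ[u_1,\dots,u_e][1/h_0]$, where the $u_i$ are algebraically independent and $h_0\in\ZZ[u]$. We consider only primes $p$ that do not divide $h_0$. Let $\kappa_p$ be an algebraic closure of $\mathbb F_p(u)$, and extend the natural map on $\ZZ[u][1/h_0]$ to a homomorphism $\Lambda\to\kappa_p$.

Fix ring generators of $\Lambda$. We say that an element has \emph{size at most} $H$ if it is a sum of at most $\exp(H)$ terms, each of which is, up to sign, a product of at most $H$ generators. The following is a version of Hadamard's inequality.

\begin{lemma}\label{ranks}
There is a constant $C_\Lambda$ with the following property. Let $\Theta$ be a matrix over $\Lambda$ whose entries have size at most $H\geq1$. Let $\rho>0$ be its rank over $K$, and $\rho_p$ its rank over $\kappa_p$. Then
\[\sum_p(\rho-\rho_p)\log p\leq C_\Lambda\,\rho\,(H+\log\rho).\]
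\end{lemma}
\begin{proof}
Passing to a submatrix, we may assume that $\Theta$ is $\rho\times\rho$. View it as an injective endomorphism of the free $\ZZ[u][1/h_0]$-module $\Lambda^\rho$. After multiplication by $h_0^{O(H)}$ its entries lie in $\ZZ[u]$, and the absolute values of the coefficients of each entry sum to $\exp(O(H))$. So its determinant $P\in\ZZ[u]$ is nonzero, with coefficients bounded by $\exp(O(\rho(H+\log\rho)))$.

Over $\mathbb F_p(u)$ this endomorphism has a cokernel of dimension at least $\rho-\rho_p$. Smith normal form over the discrete valuation ring $\ZZ[u]_{(p)}$ shows that $p^{\rho-\rho_p}$ divides $P$. Hence $\prod_p p^{\rho-\rho_p}$ divides every coefficient of $P$.
\end{proof}

In particular, a nonzero element of $\Lambda$ stays nonzero in $\kappa_p$ for all large $p$. So for large $p$ the map $\Lambda\to\kappa_p$ extends to any given finitely generated subring of $K$ containing $\Lambda$, and the usual spreading-out arguments apply.

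For large $p$, the ring $B_p=B_\Lambda\otimes_\Lambda\kappa_p$ is a normal domain of dimension $d$. The element $c$ is nonzero and lies in its Jacobian ideal, and \eqref{twist} holds. Let $R_p$ be the completion of $B_p$ at $\m$. It is a normal domain, generated by $r$ elements as a module over $\kappa_p[[x]]$. Put
\[\cE=\End_{(R_p)^p}(R_p).\]
This ring contains $R_p$ and every differential operator of order less than $p$.

\begin{lemma}\label{differentiate}
Let $J\subseteq R_p$ be an $\cE$-submodule, and let $g\in\kappa_p[[x]]$ have order $t<p$. If $c^ig\in J$, then $c^{i+t}\in J$.
\end{lemma}
\begin{proof}
By \eqref{twist}, $c^{i+|\alpha|}\partial^\alpha(g)\in J$ for all $\alpha$. For some $\alpha$ with $|\alpha|=t$, the series $\partial^\alpha(g)$ is a unit.
\end{proof}

A similar use of derivatives along a Noether normalization appears in \cite{AA,LP}. The next proposition is the only step of the proof that uses the hypothesis $\sd(R)>0$.

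\begin{proposition}\label{key}
There is $\varepsilon>0$ such that, for infinitely many primes $p$, some integer $j$ with $\varepsilon p\leq j<p$ satisfies $c^j\in\cE\cdot c^{2j}$.
\end{proposition}
\begin{proof}
Choose $\sigma>0$ such that $\ell(R/\m^{\lr{n+1}})\geq2\sigma n^d$ for infinitely many $n$. Below, $n$ is a large integer of this kind. All constants are independent of $n$ and $p$.

\smallskip\noindent\emph{Step 1: choice of constants.}
Choose $b$ with $\m^b\subseteq(x)R$; this inclusion persists in $R_p$ for large $p$. Set $j=\lfloor\tau n\rfloor$ and $k=\lfloor j/r\rfloor$, where $0<\tau\leq1/b$ is so small that
\[\ell\big(R/((c^{2j})+\m^{n+1})\big)\leq 2j\,\ell\big(R/((c)+\m^{n+1})\big)\leq\sigma n^d.\]
Then there are $a\geq\sigma n^d$ elements $f_1,\dots,f_a$ of the form $c^{2j}z^\gamma$, with $|\gamma|\leq n$, that are linearly independent modulo $\m^{\lr{n+1}}$. Note that $a=O(n^d)$.

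Fix $\eta>0$ so small that $2\eta n^d/\sigma<\binom{k+d-1}{d}$ for all large $n$. Take $C$ as in Lemma~\ref{degree}. By Lemmas~\ref{basic} and~\ref{degree},
\begin{equation}\label{charzero}
\text{the map } D^{n,C}\to(B/\m^n)^a,\ \delta\mapsto(\delta f_i)_i,\text{ has corank at most }\eta n^{2d}.
\end{equation}

\smallskip\noindent\emph{Step 2: a matrix over $\Lambda$.}
The following construction commutes with base change, so we suppress the coefficient ring. Given a linear map $\varphi\colon B_{\leq n}\to B_{\leq(C+1)n}$, put
\[
\delta_\varphi=\sum_{|\alpha|\leq n}\ \sum_{\beta\leq\alpha}\binom{\alpha}{\beta}(-z)^{\alpha-\beta}\varphi(z^\beta)\,\partial_z^{(\alpha)},
\]
where the $\partial_z^{(\alpha)}$ are divided powers. This is the unique operator of order at most $n$ from the polynomial ring to $B$ that agrees with $\varphi$ in degrees at most $n$. Set
\[\Theta'(\varphi)=\big(\delta_\varphi(z^\gamma g_l)\big)_{|\gamma|\leq n,\ l\leq s}.\]
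An operator of order at most $n$ that kills all polynomials of degree at most $n$ is zero. So if $\Theta'(\varphi)=0$, then $\delta_\varphi\circ g_l=0$ for all $l$, and $\delta_\varphi$ descends to an operator on $B$. Over $K$, every element of $D^{n,C}$ arises in this way.

Let $m$ be a fixed large multiple of $n$, so that all the values $\delta_\varphi(f_i)$ and $\delta_\varphi(z^\gamma g_l)$ lie in $B_{\leq m}$, and $m\geq n+\max_l\deg g_l$. Let $W$ be the span of the monomials in $z$ of degree between $n$ and $m$. Then $B_{\leq m}$ modulo the image of $W$ is $B/\m^n$. Indeed, a polynomial of degree less than $n$ that lies in $I+(z)^n$ is congruent modulo $W$ to a combination of the $z^\gamma g_l$ with $|\gamma|<n$. For $w\in W^a$, put
\[\Theta(\varphi,w)=\big(\Theta'(\varphi),\ (\delta_\varphi(f_i)+w_i)_{i\leq a}\big).\]

Write $\Theta$ in the monomial bases. Its entries have size $O(n)$. To see this, it suffices to show that the normal form of a monomial of degree $O(n)$ has coefficients of size $O(n)$. Some nonnegative integral weight vector selects the leading terms of the $g_l$ \cite[Proposition~1.11]{Stu}. Each reduction step replaces a monomial by boundedly many monomials of smaller weight, with coefficients from a fixed finite set. So every chain of reductions has length $O(n)$, which gives the bound.

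The rank $\rho$ of $\Theta$ over $K$ is $O(n^{2d})$, because $\varphi$ and the second component of $\Theta$ both range over spaces of dimension $O(n^{2d})$.

\smallskip\noindent\emph{Step 3: choice of the prime.}
By Lemma~\ref{ranks}, $\sum_p(\rho-\rho_p)\log p\leq C'n^{2d+1}$ for a constant $C'$. Fix $T\geq\max\{3,2C'/\eta\}$. For large $n$ we have $\sum_{n<p\leq Tn}\log p\geq Tn/2$. So some prime $p$ with $n<p\leq Tn$ satisfies $\rho-\rho_p\leq\eta n^{2d}$.

For $\kappa=K$ or $\kappa_p$, let $Q_\kappa$ be the cokernel over $\kappa$ of the map $\ker\Theta'\to(B/\m^n)^a$, $\varphi\mapsto(\delta_\varphi f_i)_i$. Then
\[\dim Q_\kappa=a\dim B_{\leq m}-\rank_\kappa\Theta+\rank_\kappa\Theta'.\]
The rank of $\Theta'$ cannot increase modulo $p$. So \eqref{charzero} gives $\dim Q_{\kappa_p}\leq2\eta n^{2d}$.

Let $J=\cE\cdot c^{2j}$, which is an ideal of $R_p$. Since $n<p$, it contains $\delta_\varphi(f_i)$ whenever $\Theta'(\varphi)=0$ over $\kappa_p$. So $Q_{\kappa_p}$ surjects onto $(R_p/(J+\m^n))^a$. As $\m^n\subseteq(x)^kR_p$, we obtain
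\begin{equation}\label{small}
\ell\big(R_p/(J+(x)^kR_p)\big)\leq\frac{2\eta n^{2d}}{a}<\binom{k+d-1}{d}.
\end{equation}

\smallskip\noindent\emph{Step 4: an element of $J$ of small order.}
Let $y_1,\dots,y_r$ generate $R_p$ over $\kappa_p[[x]]$. By \eqref{small}, there are nonzero polynomials $P_i\in\kappa_p[x]$ of degree less than $k$, and series $h_{il}\in(x)^k\kappa_p[[x]]$, such that
\[P_iy_i\equiv\sum_lh_{il}y_l\pmod J.\]
The determinant of $\operatorname{diag}(P_i)-(h_{il})$ kills $R_p/J$, so it lies in $J$. Its order is $\sum_i\ord P_i<rk\leq j<p$. By Lemma~\ref{differentiate}, $c^j\in J$. Finally, $j\geq\tau p/(2T)$, and $p\to\infty$ as $n\to\infty$.
\end{proof}

\subsection{Frobenius splittings}
We use the Krull--Schmidt description of $\cE$, as in \cite{SVdB}.

\begin{lemma}\label{trace}
Let $V$ be a simple $\cE$-module with $\dim_{\kappa_p}V>p^{d-1}$, and let $f\in R_p$ satisfy $fV\neq0$. Then some $(R_p)^p$-linear map $R_p\to(R_p)^p$ sends $f$ to a unit.
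\end{lemma}
\begin{proof}
Write $R_p=\bigoplus M_i^{\oplus m_i}$, where the $M_i$ are pairwise nonisomorphic indecomposable $(R_p)^p$-modules. Modulo its radical, $\cE$ is the product of the algebras of $m_i\times m_i$ matrices over $\kappa_p$. Say that $V$ belongs to the first factor, so that $\dim V=m_1$. From $m_1\rank M_1\leq p^d$ we get $0<\rank M_1<p$.

Let $\pi\in\cE$ be the projection onto one copy of $M_1$. Since $f$ has nonzero image in the first matrix algebra, there are $\alpha,\beta\in\cE$ such that $\pi\alpha f\beta\pi$ is a unit of the local ring $\pi\cE\pi$. After changing $\alpha$, we may assume that $\pi\alpha f\beta\pi=\pi$.

Because $(R_p)^p$ is normal, the trace of every element of $\cE$ lies in $(R_p)^p$. So $g\mapsto\operatorname{tr}(\pi\alpha g\beta\pi)$ is an $(R_p)^p$-linear map $R_p\to(R_p)^p$. It sends $f$ to $\rank M_1$, which is a unit.
\end{proof}

\begin{corollary}\label{split}
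For infinitely many $p$, there are an integer $j\geq\varepsilon p$ and a $p^{-1}$-linear map $\phi\colon B_p\to B_p$ with $\phi(c^j)\notin\m$.
\end{corollary}
\begin{proof}
Take $p$ and $j$ from Proposition~\ref{key}, so that $J=\cE c^{2j}=\cE c^j$. Let $V=J/J'$ be a simple quotient of $J$. Then $c^{2j}\notin J'$, so $c^jV\neq0$. By Lemma~\ref{differentiate}, $c^jg\notin J'$ for every nonzero $g\in\kappa_p[x]$ of degree at most $j$. Hence $\dim V\geq(\varepsilon p)^d/d!$, which exceeds $p^{d-1}$ for large $p$. Apply Lemma~\ref{trace} to $f=c^j$ and take $p$th roots. The module of $p^{-1}$-linear maps commutes with localization and completion, so $\phi$ can be chosen on $B_p$.
\end{proof}

It remains to return to characteristic zero; compare \cite[\S3]{AA}. We use the following theorem of Hochster and Huneke \cite[Theorem~1.1(c)]{HH02}. Let $\mathfrak a$ be an ideal of pure height one in a geometrically reduced affine domain over a field, and let $\operatorname{Jac}$ be the Jacobian ideal. Then $\operatorname{Jac}^{t+1}\mathfrak a^{(t)}\subseteq\mathfrak a^t$ for all $t\geq1$.

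\begin{proof}[Proof of Theorem~\ref{klt}]
Let $\omega=dx_1\wedge\dots\wedge dx_d$. Its divisor $G$ is an effective canonical divisor on $X$, supported in $V(c)$. Put $\g_m=B(-mG)$, and fix $m\geq2$ with $m>1/\varepsilon$. Let $\mu\colon Y\to X$ be a log resolution of $\g_m$ and $c$ that is an isomorphism outside $V(c)$. Let $E$ be a component of $\mu^*\dv(c)$ with $o\in\mu(E)$, and write $v=\ord_E$. We claim that
\begin{equation}\label{disc}
v(\omega)+1>v(\g_m)/m.
\end{equation}

For large $p$ these data reduce to $\kappa_p$, the ideal $\g_m$ reduces to $B_p(-mG)$, and the numbers $v(\omega)$, $v(\g_m)$, $v(c)$ do not change. So we may work over $\kappa_p$, with $j$ and $\phi$ as in Corollary~\ref{split}.

Let $\mathcal C$ be the Cartier operator on rational $d$-forms \cite[\S1.3]{BK}. Then $\phi(f)\,\omega=\mathcal C(hf\omega)$ for some $h\in\g_{p-1}$. Since $\mathcal C$ is $p^{-1}$-linear and preserves regular forms, every rational $d$-form $\xi$ satisfies $v(\mathcal C\xi)+1\geq(v(\xi)+1)/p$. Take $\xi=hc^j\omega$. As $v(\phi(c^j))=0$, we get
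\[(p-1)(v(\omega)+1)\geq v(h)+j\,v(c).\]

For $t=(p-1)i$ we have $h^{mi}\in\g_{mt}=\g_m^{(t)}$. Hence $c^{t+1}h^{mi}\in\g_m^t$ by the theorem of Hochster and Huneke. Letting $i\to\infty$ gives $v(h)/(p-1)\geq(v(\g_m)-v(c))/m$. Therefore
\[v(\omega)+1\geq\frac{v(\g_m)}{m}+\Big(\frac{j}{p-1}-\frac1m\Big)v(c)>\frac{v(\g_m)}{m},\]
which is \eqref{disc}.

Back over $K$, let $g$ be a general linear combination of generators of $\g_m$. By Bertini's theorem,
\[\mu^*\dv(g)=\sum_E\ord_E(\g_m)E+H,\]
where $E$ runs over the components of $\mu^*\dv(c)$, and $H$ is smooth and has simple normal crossings with them. Put $\Delta=\frac1m\dv(g)-G\geq0$. Then $K_X+\Delta=\frac1m\dv(g)$ is $\QQ$-Cartier, and
\[K_Y-\mu^*(K_X+\Delta)=\sum_E\Big(\ord_E(\omega)-\frac{\ord_E(\g_m)}{m}\Big)E-\frac1mH.\]
By \eqref{disc}, all coefficients exceed $-1$ over a neighborhood of $o$. So $(X,\Delta)$ is klt at $o$.
\end{proof}

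\section{Applications}

We first characterize the extreme value of the signature. Normality is needed, since $\CC[t^2,t^3]$ has differential signature one \cite{BJN}.

We use two known results. First, if $X$ is of klt type and $Z$ is a Weil divisor, then $\bigoplus_{m\geq0}\mathcal O_X(mZ)$ is finitely generated; this is a consequence of \cite{BCHM}, see \cite[Exercise~90]{Kol}. Second, let $o\in X$ be a complex klt singularity of dimension $d$. The normalized volume is the infimum of $A_X(E)^d\vol(\ord_E)$ over the prime divisors $E$ with center $o$ \cite{LiXu}, where $A_X$ is the log discrepancy. It is at most $d^d$, with equality only if $o$ is a smooth point \cite[Theorem~1.6]{LX}.

\begin{theorem}\label{one}
Let $R$ be the local ring of a normal complex variety $X$ at a closed point $o$. Then $\sd(R)=1$ if and only if $R$ is regular.
\end{theorem}
\begin{proof}
If $R$ is regular, then $\m^{\lr n}=\m^n$ and $\sd(R)=1$. Conversely, suppose that $\sd(R)=1$, and keep the notation of Section~\ref{sec-klt}. Put
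\[a=\ell(R/\m^{\lr{n+1}}),\qquad\rho=\binom{n+d}{d},\qquad m=\binom{n+d}{d+1}.\]
Let $n\to\infty$ along a sequence on which $a/\rho\to1$. Then $n(\rho-a)=o(m)$.

For $\rho$ elements $g_i\in L$ and $\rho$ operators $\theta_k=\sum b_{k\alpha}\partial^\alpha\in D^n_L$, define the Wronskians
\[W(g)=\det(\partial^\alpha g_i)\,\omega^{m},\qquad W^*(\theta)=\det(b_{k\alpha})\,\omega^{-m}.\]
They do not depend on the transcendence basis $x$. Indeed, a change of basis acts on $D^n_L$ by a block triangular matrix whose determinant is the $m$th power of the Jacobian determinant. Their product is $\det(\theta_kg_i)$. If $g_i\in R$ and $\theta_k\in D^n_R$, then both are regular on the smooth locus, so $W(g)\in R(mK_X)$ and $W^*(\theta)\in R(-mK_X)$.

Let $f_1,\dots,f_a$ lift a basis of $R/\m^{\lr{n+1}}$. By Lemma~\ref{basic} there are $\delta_1,\dots,\delta_a\in D^n_R$ such that $(\delta_if_k)$ is the identity matrix. Define $\theta_\alpha\in D^n_L$, for $|\alpha|\leq n$, by requiring that the matrix $(\theta_\alpha x^\beta)_{|\alpha|,|\beta|\leq n}$ be $c^n$ times the identity. Each $\theta_\alpha$ is a $\CC[x]$-linear combination of the operators $c^n\partial^\gamma$ with $|\gamma|\leq n$. So it lies in $D^n_R$ by \eqref{twist}.

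On the $L$-vector space $D^n_L$, the map $\Pi(\delta)=\sum\delta(f_i)\delta_i$ is an idempotent of rank $a$, and $\sum\delta(x^\alpha)\theta_\alpha=c^n\delta$. For an indeterminate $T$, compute the coefficient of $T^a$ in $\det(T\Pi+c^n)$ both directly and by the Cauchy--Binet formula. This gives
\begin{equation}\label{wronskian}
c^{n(\rho-a)}=\sum_{P}W^*\big(\delta_1,\dots,\delta_a,(\theta_\alpha)_{\alpha\in P}\big)\,W\big(f_1,\dots,f_a,(x^\alpha)_{\alpha\in P}\big),
\end{equation}
where $P$ runs over the sets of $\rho-a$ multi-indices of degree at most $n$.

Thus $c^{n(\rho-a)}$ lies in the ideal $\mathfrak t_m=R(mK_X)\,R(-mK_X)$. By Theorem~\ref{klt} and finite generation, there is $m_0>0$ such that $\mathfrak t_{m_0i}=\mathfrak t_{m_0}^i$ for all $i$. Hence $c^{m_0n(\rho-a)}\in\mathfrak t_{m_0}^m$. Since $n(\rho-a)=o(m)$, this forces $\mathfrak t_{m_0}=R$. So $K_X$ is $\QQ$-Cartier at $o$, and $X$ is klt there.

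Let $E$ be a prime divisor with center $o$, and put $v=\ord_E$. Every section of $R(-mK_X)$ has order at least $-m(A_X(E)-1)$ along $E$. Take local coordinates $t$ at a general point of $E$, with $E=\{t_1=0\}$. The operators $t_1^{\alpha_1}\partial_t^\alpha$ do not decrease $v$, and $\sum_{|\alpha|\leq n}\alpha_1=m$. So $v(W(g))\geq\sum v(g_i)-m$. Now \eqref{wronskian} gives
\begin{equation}\label{sum}
mA_X(E)\geq\sum_{i=1}^av(f_i)-o(m).
\end{equation}

Choose the $f_i$ to be a basis of their span that is compatible with the filtration by $v$. Then at most $\ell(R/\{v\geq t\})$ of them satisfy $v(f_i)<t$, and this length is at most $(\vol(v)+o(1))t^d/d!$. Summing over $1\leq t\leq n\vol(v)^{-1/d}$ gives
\[\sum_iv(f_i)\geq\sum_t\big(a-\ell(R/\{v\geq t\})\big)\geq\big(d\vol(v)^{-1/d}-o(1)\big)\,m.\]
Together with \eqref{sum}, this shows that $A_X(E)^d\vol(v)\geq d^d$ for every $E$. So $o$ is a smooth point.
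\end{proof}

\begin{theorem}[Bound on fundamental groups]\label{pi}
Let $R$ be the normal singularity given by $o\in X$, and suppose that $\sd(R)>0$.
\begin{enumerate}
\item If $U\subseteq\Spec R$ is open and its complement has codimension at least two, then $|\pi_1^{\text{\'et}}(U)|\leq1/\sd(R)$.
\item If $K=\CC$, then $|\pi_1^{\mathrm{reg}}(X,o)|\leq1/\sd(R)$. Equality holds if and only if $o\in X$ is a quotient singularity.
\end{enumerate}
\end{theorem}
\begin{proof}
Normalizing $R$ in a connected finite \'etale cover of $U$ gives a quasi-\'etale extension $R\subseteq S$. By Theorem~\ref{diffrule} it splits, and $[S:R]\sd(R)=\sd(S)\leq1$. This proves (1).

Let $K=\CC$. By Theorem~\ref{klt}, some pair $(X,\Delta)$ is klt at $o$. So $G=\pi_1^{\mathrm{reg}}(X,o)$ is finite by \cite[Theorem~1]{Bra}. By the comparison theorem, $G$ is then the \'etale fundamental group of the regular locus of $\Spec R$. Its universal cover gives an extension $R\subseteq S$ with
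\[|G|\sd(R)=\sd(S)\leq1.\]
By Theorem~\ref{one}, equality holds exactly when $S$ is regular. In that case $R=S^G$ is a quotient singularity. Conversely, a quotient singularity has the form $\CC^d/G'$ with $G'$ free of reflections, and then $S$ is regular.
\end{proof}

In two important cases the hypothesis $\sd(R)>0$ is just $D$-simplicity.

\begin{proposition}\label{simple}
Let $B$ be an affine domain over $K$ and let $R=B_\m$ for a maximal ideal $\m$. Suppose that $K$ has positive characteristic, or that $B$ is $\mathbb N$-graded with $B_0=K$ and $\m=B_{>0}$. Then $\sd(R)>0$ if and only if $R$ is $D$-simple.
\end{proposition}
\begin{proof}
One direction is Lemma~\ref{basic}. Suppose that $R$ is $D$-simple, and let $L$ be its fraction field.

First let $K$ have characteristic zero, with $B$ graded. The ring $D_L$ is left Noetherian. So the left ideal of $D_L$ generated by the homogeneous operators of negative degree on $B$ is generated by finitely many of them, say $\delta_1,\dots,\delta_s\in D^{n_0}_B$. Let $f\neq0$ be homogeneous of positive degree. Some homogeneous operator of negative degree sends $f$ to $1$, so $\delta_if\neq0$ for some $i$. By induction on the degree, an operator of order at most $n_0\deg f$ sends $f$ to $1$. So the homogeneous ideal $\m^{\lr{n_0k+1}}$ lies in $B_{>k}$ for all $k$, and $\sd(R)>0$.

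Now let $K$ have characteristic $p$. Choose a separable Noether normalization $K[x]\subseteq B$. By \cite[Lemma~6.5]{HH90}, there is a nonzero $c\in B$ such that $c^qB\subseteq\bigoplus_\alpha B^qx^\alpha$ for all $q=p^e$, where $0\leq\alpha_i<q$. Write $c^qf=\sum\phi_\alpha(f)^qx^\alpha$. Choose $\delta\in D^{n_0}_B$ with $\delta(c)\notin\m$, and put
\[\theta_\alpha(f)=\big(\delta\phi_\alpha(f)\big)^q.\]
These maps are $K$-linear, and their $(n_0+1)$-fold commutators with $q$th powers vanish. If $B$ has $N$ algebra generators, they are therefore differential operators of order less than $N(n_0+1)q$. The matrix $(\theta_\alpha x^\beta)$ is $\delta(c)^q$ times the identity. So $\ell(R/\m^{\lr{N(n_0+1)q}})\geq q^d$ for all $q$.
\end{proof}

\begin{corollary}\label{graded}
In characteristic zero, a normal affine $\mathbb N$-graded domain with $B_0=K$ that is $D$-simple is of klt type at its vertex. In positive characteristic, the regular locus of a $D$-simple normal singularity has finite \'etale fundamental group.
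\end{corollary}
\begin{proof}
Combine Proposition~\ref{simple} with Theorems~\ref{klt} and~\ref{pi}.
\end{proof}

\begin{remark}
We do not know whether Proposition~\ref{simple} holds for ungraded rings in characteristic zero. So we have not proved that every normal $D$-simple singularity is of klt type. A conjecture of Mallory predicts this for singularities of log canonical type; see \cite[Conjecture~1.2]{Kim}. Corollary~\ref{graded} settles the graded case, without the log canonical hypothesis.
\end{remark}

\section{Examples}

The first example shows that Theorem~\ref{pi}(1) applies to rings that are not F-pure. It also shows that in positive characteristic, $\sd(R)>0$ does not imply strong F-regularity.

\begin{example}
Let $K$ have characteristic $p\geq5$, and let
\[B=K[x,y,z]/(z^p-x^{p+1}-y^{p+1}).\]
This hypersurface has an isolated singularity, so it is normal. It is not F-pure, by Fedder's criterion.

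The ring $B$ is free over $A=K[x,y]$, and $B^p\subseteq A$. Given $f\neq0$, multiply it by $f^{p-1}$, apply an $A$-linear retraction $B\to A$, and then apply a differential operator on $A$ that sends $f^p$ to $1$. The composite is linear over $B^{p^e}$ for large $e$, so it is a differential operator on $B$. Thus $B$ is $D$-simple, and $\sd(B_\m)>0$ by Proposition~\ref{simple}.

For $r$ prime to $p(p+1)$, let $\mu_r$ act with weights $(p,p,p+1)$. The action is free away from the origin. The quotient is not F-pure, since F-purity ascends along quasi-\'etale covers. It has differential signature $\sd(B_\m)/r>0$, and its punctured spectrum has a connected \'etale cover of degree $r$.
\end{example}

The second example compares the three bounds mentioned in the introduction.

\begin{example}\label{toric}
Let $B\subseteq K[x_1,x_2,y_1,y_2]$ be spanned by the monomials $x_1^{a_1}x_2^{a_2}y_1^{b_1}y_2^{b_2}$ with $b_1+b_2=4(a_1+a_2)$. This is the cone over $\mathbb P^1\times\mathbb P^1$ polarized by $\mathcal O(1,4)$. Let $R$ be its local ring at the vertex.

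The $k$th graded piece has dimension $(k+1)(4k+1)$, and its monomials have total degree $5k$. Compose divided power derivatives with the monomial retraction onto $B$. The resulting operators show that the monomials of total degree less than $n$ are independent modulo $\m^{\lr n}$. So in every characteristic,
\[\sd(R)\geq 3!\cdot\frac43\cdot\frac1{5^3}=\frac8{125}.\]

In characteristic $p$, the F-signature is computed by counting the monomials of $B$ whose exponents are all less than $q=p^e$ \cite{Sin}. There are $q^3/16+O(q^2)$ of them, so $\mathrm s(R)=1/16<\sd(R)$. Hence the inequality $\sd(R)\leq\mathrm s(R)$, asked about in \cite[Remark~4.9(4)]{JS}, fails even for toric threefolds.

Over $\CC$, let $E\cong\mathbb P^1\times\mathbb P^1$ be the exceptional divisor of the blowup of the vertex. Then $\vol(\ord_E)=8$. Let $(X,\Delta)$ be any klt pair on the cone. By adjunction, the class $-K_E-A_{X,\Delta}(E)\,\mathcal O(1,4)$ is effective, so $A_{X,\Delta}(E)\leq1/2$. The normalized volume of the pair is therefore at most $1$.

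So the bound of \cite{XZ} is at least $27$, the bound of \cite{CRST} is $16$, and $1/\sd(R)\leq125/8<16$. Passing to the $r$th Veronese subring, with $r$ invertible in $K$, multiplies all three numbers by $r$ and gives examples with nontrivial fundamental group.
\end{example}

\end{document}
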